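\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Densities under rough isotropic flows]{On the continuity equation with rough isotropic noise. Densities and singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stochastic continuity equation, isotropic Brownian flows, Kraichnan model, absolute continuity, multifractal measures}
\subjclass[2020]{Primary 60H15, 60G57; Secondary 60G30, 76F25}

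\begin{abstract}
The continuity equation driven by an isotropic Brownian vector field with arbitrary spectrum is studied. An integral test on the spectrum is shown to be necessary and sufficient for solutions to keep a density. When the test fails, at each positive time one random Lebesgue null set carries all solutions. In Kraichnan's model with H\"older velocity it follows that any positive degree of compressibility makes the transported mass singular. In the weakly compressible phase its loss of dimension is proportional, up to constants, to the degree of compressibility, and its moments scale multifractally.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the stochastic continuity equation
\begin{equation}\label{SCE}
d\mu_t+\dv(\mu_t\circ dW_t)=\kappa\Delta\mu_t\,dt
\end{equation}
for measures $\mu_t$ on $\R^d$, $d\geq1$. Here $\kappa\geq0$, and $W$ is a centred Gaussian vector field with
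$\E\, W_t(x)\otimes W_s(y)=(t\wedge s)C(x-y)$ and isotropic covariance
\begin{equation}\label{cov}
C(z)=\int_0^\infty\!\!\int_{S^{d-1}}\cos(\lambda\omega\cdot z)
\big[\omega\otimes\omega\,F_P(d\lambda)+(I-\omega\otimes\omega)F_S(d\lambda)\big]\,\varsigma(d\omega).
\end{equation}
The finite measures $F_P$ and $F_S$ are the spectra of the potential and solenoidal parts of $W$, and $\varsigma$ is the uniform distribution on the sphere.

Le Jan and Raimond \cite{LR} showed that such equations have a unique solution adapted to $W$, however rough the field is. It is the conditional distribution, given $W$, of a particle carried by the field. Even for $\kappa=0$ the particle need not be a function of $W$. The aim of this paper is to decide, for every $F_P$, $F_S$ and $\kappa$, whether $\mu_t$ has a density.

For regular coefficients the answer is positive. Smooth fields generate flows of diffeomorphisms \cite{Ku}, and singular measures appear only in the limit $t\to\infty$; see \cite{BH,LJ,BGH}. For Lipschitz coefficients, $L_2$-densities of conditional distributions are propagated by \cite{KX}, and $L_p$-densities, for $p\geq2$ and in the presence of jumps, by \cite{DGG}. Sobolev coefficients with exponentially integrable derivatives are treated in \cite{FLT}. For the divergence-free Kraichnan field, which is only H\"older continuous, Drivas, Galeati and Pappalettera \cite{DGP} proved that even a Dirac mass acquires an $L_2$-density at once.

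Much less is known for fields that are both rough and compressible. In the Kraichnan model the increments of the field have variance of order $|z|^\xi$, $0<\xi<2$, and a fraction $\wp$ of the energy is potential. Gaw\c{e}dzki and Vergassola \cite{GV} found that particles separate for $\wp<d/\xi^2$ and coalesce for $\wp>d/\xi^2$; this was proved in \cite{LR}. In the first phase they computed that the pair correlation of the mass blows up like $|z|^{-\gamma}$, with $\gamma>0$ when $\wp>0$. Multifractal scaling of higher moments has been predicted by perturbative and phenomenological arguments \cite{AA,FGV,FM}. The blow-up of the pair correlation speaks against a square integrable density, but it does not exclude a density in $L_1$. As far as we know, it has remained open whether the mass is singular in this phase, and no necessary and sufficient condition for absolute continuity has been available for rough fields.

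Our first result, Theorem \ref{thm1}, gives such a condition. Let $\tau(r)$, defined in \eqref{Dtau}, be the Richardson time in which two initially coincident particles separate to distance $r$. Then densities are preserved if and only if
\[
\int_0^\infty\lambda^2\min\{1,\tau(1/\lambda)\}\,F_P(d\lambda)<\infty .
\]
Otherwise $\mu_t$ is singular for every $t>0$ and every initial measure. One consequence is that Malliavin's canonical diffusion on the circle consists of singular homeomorphisms. Our second result, Theorem \ref{thm2}, concerns the Kraichnan model. For every $\wp>0$ the mass is carried by a set of dimension at most $d-c\wp$, and for $0<\wp<d/\xi^2$ its moments are multifractal.

To prove singularity we regard the solutions with truncated spectrum as a multiplicative martingale in the sense of Kahane \cite{Ka}. We distinguish the size-biased law of the noise from its original law by a Gaussian statistic, in the spirit of the change of measure method for directed polymers \cite{La}. The main point is the choice of the statistic. It sums the divergence of each frequency band along an \emph{auxiliary} trajectory, for a time proportional to the Richardson time of the band. Under the size-biased law the separation of the two trajectories has a generator in divergence form, and this generator has an explicit Lyapunov function. For the converse we estimate an explicit invariant density, and we use Nash's argument \cite{Na} and the Gaussian smoothing of measures from \cite{KX,DGG}.

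The results are stated in Section \ref{s2}. Section \ref{s3} introduces the truncated equations. Section \ref{s4} gives second moment bounds, and Section \ref{s5} the estimates obtained by changes of measure. The two theorems are proved in Sections \ref{s6} and \ref{s7}.

We write $B(y,r)$ for open balls, $B_r=B(0,r)$, $|A|$ for Lebesgue measure, and $\mu(\varphi)=\int\varphi\,d\mu$. The centred Gaussian density with covariance $\ep I$ is $k_\ep$. The letter $N$ stands for positive constants which may change from line to line and never depend on the truncation level $n$. We write $f\asymp g$ if $N^{-1}g\leq f\leq Ng$. Initial measures are deterministic and nonnegative.

\section{Formulation of the main results}\label{s2}

The following assumption is in force throughout.

\begin{assumption}\label{A1}
The measures $F_P$ and $F_S$ on $(0,\infty)$ are finite, $F:=F_P+F_S\neq0$, and $F_S=0$ if $d=1$.
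\end{assumption}

Write $W_t=\sum_l\sigma_lw^l_t$, with independent Wiener processes $w^l$ and vector fields $\sigma_l$ such that $\sum_l\sigma_l(x)\otimes\sigma_l(y)=C(x-y)$. Define $\nu>0$ by $2\nu I=2\kappa I+C(0)$. We understand \eqref{SCE} in its It\^o form.

\begin{definition}
A process $(\mu_t)$ of finite nonnegative measures, progressively measurable in the filtration of $W$, is a solution of \eqref{SCE} if for every $\varphi\in C_b^2$ and $t\geq0$, almost surely
\begin{equation}\label{weak}
\mu_t(\varphi)=\mu_0(\varphi)+\nu\int_0^t\mu_s(\Delta\varphi)\,ds+\sum_l\int_0^t\mu_s(\sigma_l\cdot\nabla\varphi)\,dw^l_s .
\end{equation}
\end{definition}

There is exactly one solution for every finite $\mu_0$, see Lemma \ref{lem mart}, and it depends additively on $\mu_0$. Summing over unit cubes we also obtain the solution $M_t$ starting from Lebesgue measure. Set
\begin{equation}\label{Dtau}
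D(r)=\kappa+\int\min\{1,\lambda^2r^2\}\,F(d\lambda),\qquad
\tau(r)=\int_0^r\frac{s\,ds}{D(s)}\in(0,\infty],
\end{equation}
\[
\Lambda=\int\lambda^2\min\{1,\tau(1/\lambda)\}\,F_P(d\lambda).
\]
Either $\tau\equiv\infty$, or $\tau$ is an increasing bijection of $(0,\infty)$. In the latter case $\ell$ denotes its inverse.

\begin{theorem}\label{thm1}
Let $t>0$.
\begin{enumerate}
\item[(i)] If $\Lambda=\infty$, there is a random Borel set $A$ with $|A|=0$ almost surely, such that for every $\mu_0$ almost surely $\mu_t(\R^d\setminus A)=0$.
\item[(ii)] If $\Lambda<\infty$ and $\mu_0$ has a density $f$, then almost surely $\mu_t$ has a density, and $\E|d\mu_t/dx|^2_{L_2}\leq Ne^{Nt}|f|^2_{L_2}$.
\item[(iii)] If $\Lambda<\infty$ and $\tau(1)<\infty$, then for every $\mu_0$ almost surely $\mu_t$ has a density, and
$\E|d\mu_t/dx|^2_{L_2}\leq N\ell(t/N)^{-d}\mu_0(\R^d)^2$.
\item[(iv)] If $\Lambda<\infty$, $\tau(1)=\infty$ and $\mu_0$ is a Dirac mass, then almost surely $\mu_t$ is a Dirac mass.
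\end{enumerate}
The constants depend only on $d$, $\kappa$, $F_P$ and $F_S$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\kappa=0$ and $F_S\leq KF_P$ for a constant $K$. Then densities are preserved if $\int\lambda^2F(d\lambda)<\infty$. Otherwise $\mu_t$ is almost surely singular, for every $t>0$ and $\mu_0$.
\end{corollary}

\begin{proof}
Clearly $\Lambda\leq\int\lambda^2F(d\lambda)$. Conversely, let $\Lambda<\infty$. We have $D'(r)=2r\int_{(0,1/r)}\lambda^2F(d\lambda)$ almost everywhere. If $\tau(1)$ were finite, Fubini's theorem would give
\begin{equation}\label{logD}
\log D(1)-\log D(0+)=2\int\lambda^2\tau(\min\{1,1/\lambda\})\,F(d\lambda)<\infty,
\end{equation}
although $D(0+)=\kappa=0$. So $\tau\equiv\infty$ and $\int\lambda^2F(d\lambda)\leq(1+K)\Lambda$. Now apply Theorem \ref{thm1}.
\end{proof}

\begin{remark}
(a) Malliavin's canonical diffusion \cite{Ma,Fa}, lifted to $\R$, is the flow of homeomorphisms with $d=1$, $\kappa=0$ and $F_P=\sum_{k\geq2}(k^3-k)^{-1}\delta_k$. The image of a measure under this flow solves \eqref{weak}. By Corollary \ref{cor}, at each time $t>0$ the homeomorphism is almost surely singular.

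(b) If $\kappa>0$, then $\tau(r)\leq r^2/(2\kappa)$, and case (iii) applies to every field.

(c) Let $\kappa=0$, $d\geq2$, and let $F_P$ and $F_S$ have densities comparable at infinity to $\lambda^{-1-\xi_P}$ and $\lambda^{-1-\xi_S}$, where $\xi_P,\xi_S\in(0,2)$. Then $\Lambda<\infty$ if and only if $\xi_P>\xi_S$. Thus a rougher solenoidal part restores densities, although $\dv W$ is only a distribution.
\end{remark}

The next assumption describes the compressible Kraichnan model. The usual choice is $\phi(\lambda)=\lambda^{d-1}(\lambda^2+m^2)^{-(d+\xi)/2}$.

\begin{assumption}\label{A2}
We have $d\geq2$, $\kappa=0$, $\xi\in(0,2)$, $\wp\in(0,1]$ and
\[
F_P(d\lambda)=\wp\,\phi(\lambda)\,d\lambda,\qquad F_S(d\lambda)=\tfrac{1-\wp}{d-1}\,\phi(\lambda)\,d\lambda,
\]
where $\phi\geq0$ is integrable and $\lambda^{1+\xi}\phi(\lambda)\to1$ as $\lambda\to\infty$.
\end{assumption}

Set $\gamma=\xi(d+\xi)\wp/(1+\xi\wp)$. Note that $\gamma<d$ if and only if $\wp<d/\xi^2$.

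\begin{theorem}\label{thm2}
Let Assumption \ref{A2} hold and let $t>0$.
\begin{enumerate}
\item[(i)] The set $A$ in Theorem \ref{thm1}(i) can be chosen with Hausdorff dimension at most $d-c\wp$, where $c=c(d,\xi,\phi)>0$.
\item[(ii)] Let $\wp<d/\xi^2$. For every $\delta>0$ there is $N$ such that
$\E M_t(B_r)^2\leq Nr^{2d-\gamma-\delta}$ for $r\leq1$. Almost surely $M_t$ vanishes on all Borel sets of Hausdorff dimension less than $d-\gamma$. The same is true of $\mu_t$ if $\mu_0$ has a density.
\item[(iii)] There is $N$ such that for every $p\geq N$ we have
$\E M_t(B_r)^p\geq c_p\,r^{d+N\sqrt p}$ for $r\leq1$, with some $c_p>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $0<\wp<d/\xi^2$ the loss of dimension thus lies between $c\wp$ and $\xi(d+\xi)\wp$. Let $\underline d_p$ and $\overline d_p$ be the lower and upper limits, as $r\to0$, of
\[
\frac{\log\big(r^{-d}\,\E M_t(B_r)^p\big)}{(p-1)\log r}.
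\]
Then $\underline d_2\geq d-\gamma>0$, whereas $\overline d_p\to0$ as $p\to\infty$. So no single dimension governs the moments, and this is the sense in which we use the word multifractal. We do not determine the exact dimension of $M_t$ or the exact exponents.
\end{remark}

\section{The truncated equations}\label{s3}

Let $S_0=(0,1]$ and $S_j=(2^{j-1},2^j]$ for $j\geq1$. Decompose $W=\sum_jW_j$ into independent smooth fields, where $W_j$ has the spectra $F_P$ and $F_S$ restricted to $S_j$. We choose the $\sigma_l$ so that $W_j=\sum_{l\in\mathcal I_j}\sigma_lw^l$ with disjoint index sets $\mathcal I_j$. Each $\sigma_l$ then has bounded derivatives of all orders.

Put $\psi(x)=\int\cos(x\omega_1)\,\varsigma(d\omega)$ and
\[
\beta_j(r)=\int_{S_j}(1-\psi(\lambda r))\,F_P(d\lambda),\qquad b_j(z)=\nabla\beta_j(|z|),
\]
\[
g_j(z)=\dv b_j(z)=\int_{S_j}\lambda^2\psi(\lambda|z|)\,F_P(d\lambda),\qquad G_j=g_j(0).
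\]
Differentiating \eqref{cov}, we find
\begin{equation}\label{ids}
\sum_{l\in\mathcal I_j}\sigma_l(y)\dv\sigma_l(x)=b_j(y-x),\qquad
\sum_{l\in\mathcal I_j}\dv\sigma_l(y)\dv\sigma_l(x)=g_j(y-x),
\end{equation}
as well as $\sum_{l\in\mathcal I_j}(\sigma_l\cdot\nabla)\sigma_l=0$ and $\sum_{l\in\mathcal I_j}\sigma_l\cdot\nabla\dv\sigma_l=-G_j$. The sums over $j\leq n$ of $W_j,\beta_j,b_j,g_j,G_j$ are denoted by $W^n,\beta^n,b^n,g^n,G^n$.

Let $C^n$ be the covariance of $W^n$, and define $\kappa_n\geq\kappa$ by $2\nu I=2\kappa_nI+C^n(0)$. Note that $\kappa_n>0$ for all $n$, unless $\kappa=0$ and $F$ has bounded support. Take $d$-dimensional Wiener processes $V$ and $V'$, independent of each other and of $W$. Suppressing $n$, let $X_t(x)$ solve
\begin{equation}\label{flow}
dX_t=W^n(dt,X_t)+\sqrt{2\kappa_n}\,dV_t,\qquad X_0=x,
\end{equation}
and let $Y_t(y)$ solve the same equation with $V'$ in place of $V$. The It\^o and Stratonovich forms of \eqref{flow} coincide.

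We use two classical facts on equations whose covariance has bounded derivatives of all orders, see \cite[Chapter 4]{Ku}. The maps $X_t$ are smooth diffeomorphisms. For fixed $t$, the inverse $X_t^{-1}$ is the time $t$ map of \eqref{flow} driven by $s\mapsto(W_{t-s}-W_t,V_{t-s}-V_t)$. By Liouville's formula,
\begin{equation}\label{J}
J_t(x):=\det\nabla X_t(x)=\exp\Big(\int_0^t\dv W^n(ds,X_s(x))-\tfrac12G^nt\Big),
\end{equation}
which is a martingale. We write $J'_t$ for the Jacobian of $Y_t$.

Define $\mu^n_t(\varphi)=\int\E(\varphi(X_t(x))\,|\,W)\,\mu_0(dx)$, and define $M^n_t$ likewise from Lebesgue measure. Then $M^n_t$ has the stationary density
\[
\rho^n_t(y)=\E(\det\nabla X_t^{-1}(y)\,|\,W).
\]
By time reversal, for fixed $t$ the field $\rho^n_t$ has the same law as
\[
Z_t(y):=\E(J_t(y)\,|\,W).
\]
More generally, if $\mu_0=f\,dx$, then the density of $\mu^n_t$ has the law of the field $\E(f(X_t(y))J_t(y)\,|\,W)$.

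The next lemma is essentially contained in \cite{LR}. We recall the argument.

\begin{lemma}\label{lem mart}
Equation \eqref{SCE} has a unique solution. For bounded Borel $\varphi$ we have $\E(\mu_t(\varphi)\,|\,W^n)=\mu^n_t(\varphi)$, and $\mu^n_t\to\mu_t$ weakly almost surely.
\end{lemma}

\begin{proof}
By It\^o's formula and conditioning, $\mu^n$ satisfies \eqref{weak} with the same $\nu$ and with the sum restricted to $l\in\mathcal I_0\cup\dots\cup\mathcal I_n$. Let $f_l$ be finitely many deterministic step functions, and let $e_t$ be the stochastic exponential of $\sum_l\int f_l\,dw^l$. For any solution $\mu$, the measures $m_t=\E(e_t\mu_t)$ satisfy
\[
\partial_tm=\nu\Delta m-\dv\Big(m\sum_lf_l\sigma_l\Big),\qquad m_0=\mu_0 .
\]
This equation has only one solution, by duality with the backward equation. It also holds for $\E(e_t\mu^n_t)$, provided that only indices from $\mathcal I_0\cup\dots\cup\mathcal I_n$ occur. The variables $e_t$ are total in $L_2$, so uniqueness and the conditioning formula follow.

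The same argument shows that $\mu^n_t(\varphi)$ is a bounded martingale in $n$. Since $\E\mu_t^n$ does not depend on $n$, Doob's inequality shows that $(\mu^n_t)_n$ is almost surely tight. Hence it converges weakly, and passing to the limit in $L_2$ in \eqref{weak} shows that the limit is a solution.
\end{proof}

\begin{lemma}\label{lem palm}
Let $\Phi(y)$ be a nonnegative Borel function of the pair $\rho^n_t(y)$, $M^n_t(B(y,r))$. Then $\E\Phi(X_t(x))=\E\rho^n_t(0)\Phi(0)$ for all $x$, and
\[
\E\mu_t(\Phi)=\mu_0(\R^d)\,\E\rho^n_t(0)\Phi(0).
\]
\end{lemma}

\begin{proof}
By homogeneity the law of $(X_t(x)-x,\Phi(X_t(x)))$ does not depend on $x$. So for a probability density $f$,
\[
\E\Phi(X_t(0))=\int\E f(X_t(x))\Phi(X_t(x))\,dx=\E\int f\,\Phi\,\rho^n_t\,dy=\E\rho^n_t(0)\Phi(0).
\]
As $\Phi$ is determined by $W^n$, Lemma \ref{lem mart} gives $\E\mu_t(\Phi)=\E\mu^n_t(\Phi)$.
\end{proof}

The following device is taken from \cite{KX,DGG}.

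\begin{lemma}\label{lem smooth}
If $\E|\mu^n_t*k_\ep|^2_{L_2}\leq K$ for all $n$ and $\ep>0$, then almost surely $\mu_t$ has a density, and $\E|d\mu_t/dx|^2_{L_2}\leq K$.
\end{lemma}

\begin{proof}
The quantity $|\mu*k_\ep|_{L_2}^2=\iint k_{2\ep}(y-x)\,\mu(dx)\mu(dy)$ is weakly continuous in $\mu$ and increases as $\ep\downarrow0$. Hence $\E\sup_\ep|\mu_t*k_\ep|^2_{L_2}\leq K$. The claim follows by weak compactness in $L_2$.
\end{proof}

Finally, the separation $\zeta_t=Y_t(y)-X_t(x)$ is a diffusion with generator $\mathcal L^n=\sum_{i,k}a^n_{ik}\partial_{ik}$, where
\[
a^n(z)=2\nu I-C^n(z)=a^n_L(|z|)\,\hat z\otimes\hat z+a^n_N(|z|)(I-\hat z\otimes\hat z),\qquad \hat z=z/|z| .
\]
Explicitly,
\[
a^n_L(r)=2\kappa_n+\int_{(0,2^n]}\int(1-\cos\lambda r\omega_1)\big[\omega_1^2F_P(d\lambda)+(1-\omega_1^2)F_S(d\lambda)\big]\varsigma(d\omega).
\]
For $d\geq2$ the same formula, with $\omega_2$ in place of $\omega_1$ inside the square brackets, gives $a^n_N$. We have $\dv a^n=b^n$, that is,
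\begin{equation}\label{beta}
(\beta^n)'=(a^n_L)'+(d-1)(a^n_L-a^n_N)/r .
\end{equation}
Let
\[
D_n(r)=\kappa+\int_{(0,2^n]}\min\{1,\lambda^2r^2\}\,F(d\lambda)+F((2^n,\infty)),\qquad \tau_n(r)=\int_0^r\frac{s\,ds}{D_n(s)} .
\]
Then $D_n\downarrow D$ and $\tau_n\uparrow\tau$. Moreover,
\begin{equation}\label{aD}
a^n(z)\leq2D_n(|z|)I\quad\text{for all }d,\qquad a^n(z)\geq N^{-1}D_n(|z|)I\quad\text{for }d\geq2,
\end{equation}
with $N=N(d)$. For the lower bound, note that when $d\geq2$ the spherical integrals above are continuous and positive functions of $x=\lambda r>0$. They are of order $x^2$ at zero and have positive limits at infinity.

\section{$L_2$-estimates}\label{s4}

Set $R_n(t,z)=\E\rho^n_t(0)\rho^n_t(z)$. If $\kappa_n>0$, define
\[
h_n(r)=\exp\int_r^1\frac{(\beta^n)'(s)}{a^n_L(s)}\,ds .
\]
We also write $h_n$ for the smooth function $h_n(|z|)$ on $\R^d$. It satisfies
\begin{equation}\label{heq}
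a^n\nabla h_n+b^nh_n=0 .
\end{equation}

\begin{lemma}\label{lem R}
We have $R_n(t,z)\leq e^{G^nt}$. If $\kappa_n>0$ and $\inf h_n>0$, then $R_n(t,z)\leq h_n(z)/\inf h_n$. If $\mu_0=f\,dx$, then $\E|d\mu^n_t/dx|^2_{L_2}\leq R_n(t,0)|f|^2_{L_2}$.
\end{lemma}

\begin{proof}
Let $\Pi_t=J_t(0)J'_t(z)$ and $\zeta_t=Y_t(z)-X_t(0)$, so that $R_n(t,z)=\E\Pi_t$. By \eqref{ids} and \eqref{J}, the process $\Pi$ has drift $\Pi g^n(\zeta)$, and $d\langle\Pi,\zeta\rangle=2\Pi b^n(\zeta)\,dt$. Since $g^n\leq G^n$, the first bound follows. The drift of $\Pi h_n(\zeta)$ is $\Pi$ times
\[
\mathcal L^nh_n+2b^n\cdot\nabla h_n+g^nh_n=\dv(a^n\nabla h_n+b^nh_n)=0 .
\]
So $\E\Pi_th_n(\zeta_t)\leq h_n(z)$, which gives the second bound. By time reversal and homogeneity,
\[
\E|d\mu^n_t/dx|^2_{L_2}=\E\,J_t(0)J'_t(0)\int f(y+X_t(0))f(y+Y_t(0))\,dy ,
\]
and the last claim follows from the Cauchy--Schwarz inequality.
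\end{proof}

\begin{lemma}\label{lem h}
(a) Let $d\geq2$ and $\kappa_n>0$ for all $n$. For every $r_0\in(0,1]$ we have $h_n\asymp1$ on $[r_0,\infty)$, uniformly in $n$.

(b) Let $d\geq1$, $\Lambda<\infty$ and $\tau(1)<\infty$. Then $\kappa_n>0$ and $a^n\geq N^{-1}DI$ for all $n$, and $h_n\asymp1$ on $[0,\infty)$, uniformly in $n$.
\end{lemma}

\begin{proof}
Put $m(x)=\min\{x^2,x^{-1/2}\}$. For $d\geq2$, the Fourier transform of a smooth density on the sphere decays like $x^{-(d-1)/2}$, see \cite[Chapter VIII]{St}. Therefore
\begin{equation}\label{decay}
|1-\psi(x)-\min\{1,x^2\}|+\Big|\int(1-\cos x\omega_1)(\omega_1^2-\omega_2^2)\,\varsigma(d\omega)\Big|\leq Nm(x).
\end{equation}

(a) By \eqref{aD} we have $a^n_L\asymp1$ on $[r_0,\infty)$. By \eqref{decay},
\[
\int_0^\infty|a^n_L-a^n_N|\,\frac{dr}r\leq NF((0,\infty))\int_0^\infty m(x)\,\frac{dx}x<\infty .
\]
Now divide \eqref{beta} by $a_L^n$ and integrate.

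(b) If $\kappa_n=0$ for some $n$, then $D(r)\leq Nr^2$, which contradicts $\tau(1)<\infty$.

If $d=1$, then \eqref{logD} shows that $\kappa=D(0+)>0$. So $a^n\asymp1\asymp D$, and $h_n(r)=a^n_L(1)/a^n_L(r)$ by \eqref{beta}. This proves (b) for $d=1$.

Let $d\geq2$. The bound on $a^n$ is in \eqref{aD}. Set $\varrho(r)=\int m(\lambda r)\,F_P(d\lambda)$, and note that $\varrho\leq D$. Since $D$ increases, $\tau(r)\geq r^2/(2D(r))$. Thus for $\lambda>1$,
\[
\int_0^1\frac{m(\lambda r)}{rD(r)}\,dr\leq\lambda^2\tau(1/\lambda)+\frac2{D(1/\lambda)}\leq5\lambda^2\tau(1/\lambda).
\]
For $\lambda\leq1$ the same integral is at most $\tau(1)$. Hence
\begin{equation}\label{dini}
\int_0^1\frac{\varrho(r)}{rD(r)}\,dr<\infty .
\end{equation}
As $\varrho(s)\geq\varrho(r)/4$ for $s\in[r/2,r]$, it follows that $\varrho(r)/D(r)\to0$ as $r\to0$.

The function $(\beta^n)'$ may oscillate, so we split it. Put
\[
\bar\beta(r)=\int_{(0,2^n]}\min\{1,\lambda^2r^2\}\,F_P(d\lambda),\qquad
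\tilde\beta=\beta^n-\bar\beta,\qquad \bar a=a^n_L-\tilde\beta .
\]
These functions are locally Lipschitz. By \eqref{beta}, \eqref{aD} and \eqref{decay},
\[
0\leq\bar\beta'\leq2\varrho/r,\qquad|\tilde\beta|\leq N\varrho,\qquad|\bar a'|\leq ND_n/r .
\]
Choose $r_0\leq1$, independent of $n$, such that $|\tilde\beta|\leq a^n_L/2$ on $(0,r_0]$. On this interval, almost everywhere,
\[
\frac{(\beta^n)'}{a^n_L}=\Big(\log\frac{a^n_L}{\bar a}\Big)'+\frac{\bar\beta'}{a^n_L}+\frac{\bar a'\tilde\beta}{\bar a\,a^n_L}.
\]
Here $a^n_L/\bar a\in[2/3,2]$, and the last two terms are bounded in modulus by $N\varrho/(rD)$. By \eqref{dini} the oscillation of $\log h_n$ on $[0,r_0]$ is bounded uniformly in $n$. Together with (a) this proves (b).
\end{proof}

\begin{lemma}\label{lem nash}
Let $\Lambda<\infty$ and $\tau(1)<\infty$. Then the semigroup $P^n_t$ generated by $\mathcal L^n$ satisfies
$|P^n_tf|_{L_\infty}\leq N\ell(t/N)^{-d}|f|_{L_1}$.
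\end{lemma}

\begin{proof}
We first show that for $f\in W^1_2\cap L_1$,
\begin{equation}\label{sp}
\int f^2\,dz\leq N\int\min\{1,|z|^2\}|\nabla f|^2\,dz+N|f|^2_{L_1}.
\end{equation}
The integral of $f^2$ over $\{|z|\geq1\}$ has this bound by Poincar\'e's inequality on the grid cubes of diameter $1/2$ which meet that set. For compactly supported $w$, the identity $d\int w^2=-2\int w\,z\cdot\nabla w$ gives $\int w^2\leq4d^{-2}\int|z|^2|\nabla w|^2$. Apply this to $w=\chi f$, with a cutoff $\chi$ equal to $1$ on $B_1$ and supported in $B_2$. The term containing $\nabla\chi$ lives on $\{|z|\geq1\}$, so \eqref{sp} follows.

By \eqref{heq}, $\mathcal L^nf=h_n^{-1}\dv(h_na^n\nabla f)$. So $P^n_t$ is a symmetric Markov semigroup with respect to $h_n\,dz$, with Dirichlet form $\mathcal E(f)=\int h_n\nabla f\cdot a^n\nabla f\,dz$. Let $\|\cdot\|_p$ be the norm of $L_p(h_n\,dz)$. We have $D(|z|)\geq D(r)\min\{1,|z|^2/r^2\}$. Hence rescaling \eqref{sp} and using Lemma \ref{lem h}(b) gives
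\[
\|f\|_2^2\leq N\frac{r^2}{D(r)}\,\mathcal E(f)+N_1r^{-d}\|f\|_1^2\qquad\text{for all }r>0 .
\]
Let $\|f\|_1=1$ and $y(t)=\|P^n_tf\|_2^2$, and define $r(t)$ by $y=2N_1r^{-d}$. Then $y'=-2\mathcal E(P^n_tf)\leq-yD(r)/(Nr^2)$. This means that $\frac{d}{dt}\tau(r(t))\geq1/N$, with a new $N$. Thus $y(t)\leq2N_1\ell(t/N)^{-d}$. By symmetry, the norm of $P^n_{2t}$ from $L_1$ to $L_\infty$ is at most the square of the norm of $P^n_t$ from $L_1$ to $L_2$.
\end{proof}

\section{Changes of measure}\label{s5}

In this section $\kappa_n>0$. The function
\[
u_n(z)=\frac1d\int_0^{|z|}\frac{s\,ds}{a^n_L(s)}
\]
is smooth, and $a^n\nabla u_n=z/d$. Together with \eqref{aD} this gives
\begin{equation}\label{u}
\dv(a^n\nabla u_n)=1,\qquad u_n(z)\geq\frac{\tau_n(|z|)}{2d}\geq\frac{|z|^2}{4dD_n(|z|)} .
\end{equation}

Fix $t>0$ and deterministic times $t_0,\dots,t_n\in[0,t]$. Let $dQ^x=J_t(x)\,dP$ and $\zeta_s=Y_s(0)-X_s(x)$, and set
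\[
v=\sum_{j\leq n}t_jG_j,\qquad H=\sum_{j\leq n}G_j\int_0^{t_j}\one_{|\zeta_s|>2^{-j}}\,ds .
\]

\begin{lemma}\label{lem test}
Under $Q^x$ the process $\zeta$ is a diffusion on $[0,t]$ with generator $\dv(a^n\nabla\,\cdot)$. If $v>0$, $\pi$ is a probability measure on $\R^d$ and $K>0$, then
\[
\E\min\{\pi(\rho^n_t),K\}\leq(K+1)e^{-v/128}+\int Q^x(H>v/6)\,\pi(dx).
\]
\end{lemma}

\begin{proof}
By \eqref{J} and Girsanov's theorem, under $Q^x$ each $w^l$ occurring in $W^n$ has drift $\dv\sigma_l(X_s(x))$. By \eqref{ids} the drift of $X$ is $b^n(0)=0$, and the drift of $Y$ is $b^n(\zeta)$. Since $b^n=\dv a^n$, this proves the first claim.

Consider the statistic
\[
\Xi=\sum_{j\leq n}\int_0^{t_j}\dv W_j(ds,Y_s(0)).
\]
It is the terminal value of a continuous martingale with deterministic bracket. So under $P$ it is centred Gaussian with variance $v$. Under $Q^x$,
\[
\Xi=\tilde\Xi+\sum_{j\leq n}\int_0^{t_j}g_j(\zeta_s)\,ds,
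\]
where $\tilde\Xi$ is centred Gaussian with variance $v$. Since $\psi\geq-1$ and $\psi(x)\geq1-x^2/2$, we have $g_j(z)\geq G_j(\frac12-\frac32\one_{|z|>2^{-j}})$. Therefore $\Xi\geq\tilde\Xi+v/4$ on $\{H\leq v/6\}$. For $\Gamma=\{\Xi>v/8\}$ we obtain
\[
P(\Gamma)\leq e^{-v/128},\qquad Q^x(\Gamma^c)\leq e^{-v/128}+Q^x(H>v/6).
\]
The event $\Gamma$ is determined by $W$ and $V'$, and does not involve $V$. Hence $\E Z_t(x)\one_{\Gamma^c}=Q^x(\Gamma^c)$. It remains to take expectations in
\[
\min\{\pi(Z_t),K\}\leq K\one_\Gamma+\pi(Z_t)\one_{\Gamma^c},
\]
and to recall that $Z_t$ and $\rho^n_t$ have the same law.
\end{proof}

In the next two lemmas Assumption \ref{A2} holds, and $\eta=2-\xi$. For $r\leq1$ and for $j$ not less than some $j_0=j_0(\xi,\phi)$,
\begin{equation}\label{scal}
D_n(r)\asymp\max\{r,2^{-n}\}^\xi,\qquad G_j\asymp\wp\,2^{\eta j}.
\end{equation}
By \eqref{aD} it follows that $u_n(z)\asymp|z|^\eta$ for $2^{-n}\leq|z|\leq1$. All these constants depend only on $d$, $\xi$ and $\phi$.

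\begin{lemma}\label{lem quant}
There is $c=c(d,\xi,\phi)>0$ such that for all sufficiently large $n$, with $r=2^{-n}$,
\[
\E\min\big\{M^n_t(B_r)/|B_r|,\ r^{-c\wp}\big\}\leq3r^{c\wp}.
\]
\end{lemma}

\begin{proof}
The constants in this proof depend only on $d$, $\xi$ and $\phi$. Take $j_1\geq j_0$ with $2^{-\eta j_1}\leq t$. For $\ep\in(0,1)$ let $t_j=\ep2^{-\eta j}$ if $j_1\leq j\leq n$, and $t_j=0$ otherwise. Assume $n\geq\max\{2j_1,1/\ep\}$. Then $v\geq\ep\wp n/N$.

Let $|x|\leq r$. We have $\one_{|z|>2^{-j}}\leq N2^{\eta j}u_n(z)$ for $j\leq n$, and
\[
\sum_{j_1\leq j\leq n}4^{\eta j}\one_{s\leq t_j}\leq N\ep^2(s+t_n)^{-2}.
\]
Consequently
\[
H\leq N\wp\,\ep^2\,\Theta,\qquad\text{where}\quad\Theta=\int_0^{t_{j_1}}\frac{u_n(\zeta_s)}{(s+t_n)^2}\,ds .
\]
By Lemma \ref{lem test} and \eqref{u}, under $Q^x$ we have $u_n(\zeta_s)=u_n(x)+s+m_s$ with a continuous local martingale $m$. By \eqref{aD} and \eqref{u},
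\[
d\langle m\rangle_s=\frac{2|\zeta_s|^2}{d^2a^n_L(|\zeta_s|)}\,ds\leq N_1u_n(\zeta_s)\,ds .
\]
It\^o's formula for the nonnegative process $u_n(\zeta_s)/(s+t_n)$ gives
\[
\Theta\leq\frac{u_n(x)}{t_n}+\log\Big(1+\frac{t_{j_1}}{t_n}\Big)+\hat m\leq Nn+\hat m,
\qquad\hat m=\int_0^{t_{j_1}}\frac{dm_s}{s+t_n}.
\]
The bracket of $\hat m$ is at most $N_1\Theta$. By the exponential supermartingale inequality, $\hat m\leq n+\Theta/2$ outside an event of $Q^x$-probability at most $e^{-n/N_1}$. Outside this event $\Theta\leq Nn$, and so $H\leq N\wp\ep^2n$.

Fix $\ep=\ep(d,\xi,\phi)$ so small that the last bound implies $H\leq v/6$. Then choose $c$ so small that $e^{-v/128}\leq r^{2c\wp}$ and $e^{-n/N_1}\leq r^{c}$. Lemma \ref{lem test}, with $\pi$ uniform on $B_r$ and $K=r^{-c\wp}$, finishes the proof.
\end{proof}

\begin{lemma}\label{lem sink}
There is $N$ such that for $p\geq N$ and all sufficiently large $n$ there is $T\in(0,t]$ with
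\[
\E M^n_T\big(B(X_T(0),2^{-n-2})\big)^{p-1}\geq c_p\,e^{-N\sqrt p\,n},
\]
where $c_p>0$ does not depend on $n$.
\end{lemma}

\begin{proof}
Here constants may depend on $\wp$. Let $\theta=\sqrt p\geq2$, and take $j_1\geq\max\{j_0,1\}$ with $\sum_{j\geq j_1}2d/G_j\leq t$. Let $U_{j_1},\dots,U_n$ be consecutive time intervals starting at $0$, of lengths $|U_j|=2d/(\theta G_j)$, and let $T$ be their total length. Write $X=X(0)$. Let $e$ be the terminal value of the stochastic exponential of
\[
-\theta\sum_{j=j_1}^n\int_{U_j}\dv W_j(ds,X_s).
\]
The bracket of this martingale is deterministic and at most $2d\theta n$. Under $dQ=e\,dP$, the process $\zeta=Y(y)-X$ has drift $-\theta b_j(\zeta)$ on $U_j$.

For $|z|\leq2^{-j}$, the inequality $x\sin x\geq x^2/2$ on $[-1,1]$ gives $z\cdot b_j(z)\geq G_j|z|^2/(2d)$. For such $z$ also $a^n(z)\leq N4^{-j}G_jI$, by \eqref{aD} and \eqref{scal}.

Suppose that $|\zeta|\leq2^{-j-1}$ at the beginning of $U_j$, and measure time $s$ from that moment. Put $k=\theta G_j/d$, so that $k|U_j|=2$. By It\^o's formula, for $s\leq|U_j|$ and until $\zeta$ leaves $B_{2^{-j}}$,
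\[
e^{ks}|\zeta_s|^2\leq4^{-j}\big(\tfrac14+N\theta^{-1}+m_s\big),
\]
where $m$ is a martingale starting from $0$ with bracket at most $N/\theta$. Let $\theta$ be large. By Doob's inequality, with conditional probability at least $1-N/\theta$ the right-hand side stays below $\frac5{16}4^{-j}$. On this event $\zeta$ does not leave the ball. Since $5e^{-2}<1$, on this event also $|\zeta|<2^{-j-2}$ at the end of $U_j$. By induction over $j$,
\[
Q(|\zeta_T|<2^{-n-2})\geq e^{-Nn/\theta}\qquad\text{for }|y|\leq2^{-j_1-1}.
\]

Let $\Phi=M^n_T(B(X_T,2^{-n-2}))$. Then $\Phi=\int P(|Y_T(y)-X_T|<2^{-n-2}\,|\,W,V)\,dy$, and $e$ is determined by $W$ and $V$. Hence
\[
\E e\Phi\geq|B_{2^{-j_1-1}}|\,e^{-Nn/\theta}.
\]
For $q=p-1$ and $q'=q/(q-1)$ we have $(\E e^{q'})^{1/q'}\leq\exp(d\theta n/(q-1))$, where $e^{q'}$ is the power of the random variable $e$. H\"older's inequality now gives
\[
\E\Phi^q\geq c_p\exp(-Nnq/\theta-2d\theta n),
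\]
which is the claim, because $q\leq\theta^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s6}

\noindent\textbf{Step I.} Let $\Lambda=\infty$. Then $F_P$ has unbounded support, so $\kappa_n>0$ for all $n$. Fix $\ep\in(0,t]$ and apply Lemma \ref{lem test} with
\[
\pi=\delta_0,\qquad K=1,\qquad t_j=\ep\min\{1,\tau_n(2^{-j})\}.
\]
By \eqref{u}, It\^o's formula and Fatou's lemma, $\E_{Q^0}u_n(\zeta_s)\leq s$. So for $s\leq t_j$,
\[
Q^0(|\zeta_s|>2^{-j})\leq\frac{2ds}{\tau_n(2^{-j})}\leq2d\ep .
\]
Thus $\E_{Q^0}H\leq2d\ep v$, and $Q^0(H>v/6)\leq12d\ep$.

As $D$ increases, $\tau(2r)\leq4\tau(r)$. By monotone convergence,
\[
\lim_{n\to\infty}v=\ep\sum_{j\geq0}G_j\min\{1,\tau(2^{-j})\}
\geq\frac\ep4\int_{(1,\infty)}\lambda^2\min\{1,\tau(1/\lambda)\}\,F_P(d\lambda)=\infty .
\]
Letting $n\to\infty$ and then $\ep\to0$ in Lemma \ref{lem test}, we obtain
\[
\delta_n:=\E\min\{\rho^n_t(0),1\}\to0 .
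\]
Let $A_n=\{y:\rho^n_t(y)>1\}$. By stationarity $\E|A_n\cap B_R|\leq\delta_n|B_R|$ for every $R$. By Lemma \ref{lem palm},
\[
\E\mu_t(\R^d\setminus A_n)\leq\delta_n\,\mu_0(\R^d).
\]
Choose a subsequence with $\sum_k\delta_{n_k}<\infty$, and put $A=\liminf_kA_{n_k}$. This set does not depend on $\mu_0$, and (i) follows from the Borel--Cantelli lemma.

\medskip
\noindent\textbf{Step II.} Let $\Lambda<\infty$. If $\tau\equiv\infty$, then $G^n\leq\Lambda$, and $R_n(t,0)\leq e^{\Lambda t}$ by Lemma \ref{lem R}. If $\tau(1)<\infty$, then $R_n(t,0)\leq N$ by Lemmas \ref{lem R} and \ref{lem h}. In both cases Lemmas \ref{lem R} and \ref{lem smooth} give (ii) for $f\in L_1\cap L_2$. Any nonnegative $f\in L_1$ is a countable sum of nonnegative functions from $L_1\cap L_2$, so (ii) follows by additivity.

If $\tau(1)<\infty$, then for any $\mu_0$ Lemma \ref{lem nash} gives
\[
\E|\mu^n_t*k_\ep|^2_{L_2}=\iint P^n_tk_{2\ep}(y-x)\,\mu_0(dx)\mu_0(dy)\leq N\ell(t/N)^{-d}\mu_0(\R^d)^2 .
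\]
By Lemma \ref{lem smooth} this proves (iii).

\medskip
\noindent\textbf{Step III.} Let $\Lambda<\infty$, $\tau\equiv\infty$ and $\mu_0=\delta_x$. Then $\kappa=0$ and $G^n\leq\Lambda$. If $\kappa_n=0$ for some $n$, then $\mu_t=\delta_{X_t(x)}$. Otherwise consider $\zeta=Y(x)-X(x)$ under $P$.

For $d\geq2$, the bound $|b^n(z)|\leq\Lambda|z|$, together with \eqref{aD} and \eqref{u}, gives
\[
\mathcal L^nu_n=1-b^n\cdot\nabla u_n\leq1+Nu_n .
\]
Hence $\E u_n(\zeta_t)\leq te^{Nt}$, while $\inf_{|z|\geq r}u_n\geq\tau_n(r)/(2d)\to\infty$ for every $r>0$. For $d=1$ we have $a^n(z)\leq2\kappa_n+\Lambda z^2/2$, and so $\E\zeta_t^2\leq4\kappa_nte^{\Lambda t}\to0$.

In both cases $\zeta_t\to0$ in probability as $n\to\infty$. By Lemma \ref{lem mart},
\[
\E\iint\min\{1,|y-z|\}\,\mu_t(dy)\mu_t(dz)=\lim_{n\to\infty}\E\min\{1,|\zeta_t|\}=0,
\]
which proves (iv). \qed

\section{Proof of Theorem \ref{thm2}}\label{s7}

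\noindent\textbf{Step I.} Let $r=2^{-n}$ and $K=r^{-c\wp}$, with $c$ from Lemma \ref{lem quant}. Put
\[
\bar\rho(y)=M^n_t(B(y,r))/|B_r|,\qquad A_n=\{y:M^n_t(B(y,2r))\geq K|B_r|\}.
\]
If $0\notin A_n$, then $\bar\rho(x)<K$ for all $x\in B_r$. Averaging over $x$ and using stationarity, for large $n$ we get
\[
\E\rho^n_t(0)\one_{0\notin A_n}\leq\frac1{|B_r|}\int_{B_r}\E\rho^n_t(0)\one_{\bar\rho(x)<K}\,dx
=\E\bar\rho(0)\one_{\bar\rho(0)<K}\leq3r^{c\wp}.
\]
By Lemma \ref{lem palm} and the Borel--Cantelli lemma, for every $\mu_0$ the set $A=\liminf_nA_n$ almost surely carries $\mu_t$.

A $4r$-separated subset of $A_n\cap B_R$ has at most $M^n_t(B_{R+2})/(K|B_r|)$ points. The nonnegative martingale $M^n_t(B_{R+2})$, $n\geq0$, is almost surely bounded. So almost surely $A_n\cap B_R$ is covered by $O(r^{-d+c\wp})$ balls of radius $4r$. This proves (i).

\medskip
\noindent\textbf{Step II.} Let $\gamma<d$ and $0<\delta<\min\{\gamma,d-\gamma\}$. Let $a_L$ and $a_N$ be the components of $a=C(0)-C$. We have
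\[
\int|\omega_1|^\xi\omega_1^2\,d\varsigma=\frac{1+\xi}{d+\xi}\int|\omega_1|^\xi\,d\varsigma,\qquad
\int|\omega_1|^\xi\omega_2^2\,d\varsigma=\frac1{d+\xi}\int|\omega_1|^\xi\,d\varsigma .
\]
By scaling it follows that, for a constant $c'>0$ and as $r\to0$,
\[
a_L(r)\sim c'(1+\xi\wp)\,r^\xi,\qquad a_N(r)\sim c'\Big(1+\frac{\xi(1-\wp)}{d-1}\Big)r^\xi .
\]
In particular $(d-1)(a_L-a_N)/a_L\to\gamma-\xi$. Moreover $|a^n-a|\leq N2^{-\xi n}$. So there are $K$ and $r_0\leq1$ such that on $[K2^{-n},r_0]$,
\[
a^n_L(r)\asymp r^\xi,\qquad\Big|(d-1)\frac{a^n_L-a^n_N}{a^n_L}-(\gamma-\xi)\Big|\leq\delta .
\]
By \eqref{beta} and Lemma \ref{lem h}(a), on this interval
\[
N^{-1}r^{-\gamma+\delta}\leq h_n(r)\leq Nr^{-\gamma-\delta}.
\]
On $[0,K2^{-n}]$ we have $|(\beta^n)'|/a^n_L\leq G^nr/(2\kappa_n)\leq N4^nr$, so $\log h_n$ has bounded oscillation there. Thus for large $n$ we have $\inf h_n\geq N^{-1}$, and Lemma \ref{lem R} gives
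\[
R_n(t,z)\leq N(1+|z|^{-\gamma-\delta}).
\]
Hence $\E M^n_t(B_r)^2\leq Nr^{2d-\gamma-\delta}$ for $r\leq1$. By martingale convergence and Fatou's lemma the same bound holds for $M_t$.

Summing over dyadic scales and using stationarity, we obtain
\[
\E\int_{B_R}\int_{B_R}|x-y|^{-s}\,M_t(dx)M_t(dy)<\infty\qquad\text{for }0<s<d-\gamma,\ R>0 .
\]
A measure of finite $s$-energy vanishes on sets of Hausdorff dimension less than $s$, see \cite[Chapter 8]{Mt}. If $\mu_0$ has a density, then $\mu_0$ is a countable sum of measures dominated by Lebesgue measure, and so $\mu_t\ll M_t$. This proves (ii).

\medskip
\noindent\textbf{Step III.} Let $r=2^{-n-2}$, and take $T\leq t$ from Lemma \ref{lem sink}. For $x\in B_r$ we have $B_r\subset B(x,2r)$. So by Lemma \ref{lem palm}, and averaging over $x$ as in Step I,
\[
\E M^n_T(B(X_T(0),r))^{p-1}=\E\rho^n_T(0)M^n_T(B_r)^{p-1}\leq|B_r|^{-1}\,\E M^n_T(B_{2r})^p .
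\]
The process $s\mapsto\int_{B_{2r}}Z_s\,dy$ is a martingale, and for each $s$ it has the law of $M^n_s(B_{2r})$. Two applications of Jensen's inequality therefore give
\[
\E M^n_T(B_{2r})^p\leq\E M^n_t(B_{2r})^p\leq\E M_t(B_{2r})^p .
\]
With Lemma \ref{lem sink} this proves (iii) for all small dyadic radii. Monotonicity in the radius extends it to all $r\leq1$. \qed

\end{document}
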